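\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\def\R{\mathbb R}
\def\H{\mathbb H}
\def\D{\mathcal D}
\def\V{\mathcal V}
\def\G{\mathcal G}
\def\E{\mathcal E}
\def\II{\mathrm{I\!I}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Scalar curvature and average area ratio in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a smooth map of nonzero degree from a closed $n$-manifold with scalar curvature at least $-n(n-1)$ to a closed hyperbolic $n$-manifold, $n\geq 3$. We show that the preimages of totally geodesic hypersurfaces have average area ratio at least $|\deg T|$, with equality only for Riemannian coverings. This establishes, for hypersurfaces in every dimension, the inequality that Gromov conjectured in dimension three. The bound persists when each preimage is replaced by a homologous hypersurface, and it fails in every codimension larger than one.

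The proof uses neither Ricci flow nor spinors. It is based on Jacobi fields with values in Minkowski space.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature should keep a hyperbolic manifold from being made small. Whether it does, and with which constant, depends on what is measured. Dirac operators give a sharp bound for the bottom of the spectrum of the universal cover \cite{ono,davaux}. For the volume there is a recent bound with a dimensional constant \cite{openai}. For the volume entropy there is no bound at all \cite{KSX}. We refer to \cite{gromov4} for a survey.

This paper is about area. To our knowledge, the sharp results that hold for all metrics are three-dimensional and rest on Ricci flow with surgery. The stability inequality of Schoen and Yau \cite{SY} is available in all dimensions but, used in the standard way, it loses a constant factor in hyperbolic space. We recover that factor by considering all hyperplanes at once and using the Jacobi fields obtained by moving the hyperplane.

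Throughout, $(N,h_0)=\H^n/\Gamma$ is a closed oriented hyperbolic manifold with $n\geq3$, $(M,g)$ is a closed connected oriented Riemannian $n$-manifold with scalar curvature $R(g)$, and $T:M\to N$ is a smooth map of degree $d\neq0$.

\subsection{Average Area Ratio}
The {\em average area ratio of $T$} is
$$
{\rm Area}_T(g/h_0):=\frac1{\vol(N)}\int_M\int_{S^{n-1}}|T^*\xi|_g\,d\xi\,dV_g(x),
$$
where $d\xi$ is the uniform probability measure on the unit covectors at $T(x)$. By the coarea formula, this is the average $g$-area of the preimage of a totally geodesic hypersurface, per unit of hyperbolic area. The whole preimage is counted, including its part in the critical set of $T$. If $n=3$ and the critical set is null, this is the quantity studied in \cite{LN}.

For $n=3$ and $R(g)\geq-6$, Gromov proved that ${\rm Area}_T(g/h_0)\geq |d|/3$ and conjectured that the optimal bound is $|d|$ \cite[Section 2.4.C]{gromov}. Lowe and Neves \cite{LN}, following \cite{CMN,lowe}, proved this for local diffeomorphisms; see \cite{JVP} for related work on cusped manifolds. For $n\geq4$, Jiang \cite{jiang} conjectured the same bound for averages over $2$-planes and proved it for $T={\rm Id}$ and $g$ near $h_0$.

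\subsection{Least Area Ratio}
A stronger question arises if each preimage is allowed to decrease its area independently of the others.

Let $\widehat M\to M$ be the $\Gamma$-cover pulled back from $\H^n\to N$, and denote the lifted map $\widehat M\to\H^n$ by $T$ as well. Let $\D$ be the space of co-oriented hyperplanes $D_y\subset\H^n$. Its invariant measure $dy$ is normalized by $\int_\D\area(D_y\cap U)\,dy=\vol(U)$. Let $r(x,y)$ be the signed distance from $T(x)$ to $D_y$, and let $u_0$ be the characteristic function of $\{r<0\}$. An integral without a domain is taken over $(\widehat M\times\D)/\Gamma$.

A $\Gamma$-invariant Borel function $u:\widehat M\times\D\to[0,1]$ is {\em admissible} if $\int|r|\,|u-u_0|\,dV_g<\infty$. The {\em least area ratio of $T$} is
$$
A_T(g/h_0):=\frac1{\vol(N)}\inf\Big\{\int|Du|_g: u\text{ admissible}\Big\},
$$
where $|Du|_g$ is the total variation in the variable $x$. The choice $u=u_0$ gives
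\begin{equation}\label{relax}
A_T(g/h_0)\leq{\rm Area}_T(g/h_0).
\end{equation}

\subsection{Main Theorems}

\begin{thm}\label{aar.thm}
If $R(g)\geq-n(n-1)$, then
$${\rm Area}_T(g/h_0)\geq|d|,$$
and equality holds if and only if $T$ is a Riemannian covering.
\end{thm}

There is no spin hypothesis and no upper bound on $n$. We derive Theorem \ref{aar.thm} from the next result.

\begin{thm}\label{lar.thm}
If $R(g)\geq-n(n-1)$, then
$$A_T(g/h_0)\geq|d|,$$
and equality implies that $g$ has constant curvature $-1$.
\end{thm}

In dimension three, the minimal surface entropy of \cite{CMN} is twice the reciprocal of an asymptotic area ratio of closed surfaces \cite[Proposition 2.1]{MN}. The following corollary is therefore a higher-dimensional counterpart of the entropy bound in \cite{LN}. For a closed, co-oriented, immersed, totally geodesic hypersurface $S=D_y/{\rm Stab}_\Gamma(y)$, let $\area_g([S])$ be the infimum of the $g$-area in its homotopy class. Arithmetic manifolds of simplest type, which exist in every dimension, contain infinitely many such $S$.

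\begin{cor}\label{closed.cor}
Let $g$ be a metric on $N$ with $R(g)\geq-n(n-1)$ which is not isometric to $h_0$. There is $c>0$ such that, for all but finitely many $S$,
$$\area_g([S])\geq(1+c)\area_{h_0}(S).$$
\end{cor}

Exceptions must be allowed, as an example in the introduction of \cite{LN} shows.

Finally, codimension one is the right setting for these results. Let ${\rm Area}^k_{\rm Id}(g/h_0)$ be the average, over the bundle of tangent $k$-planes of $(N,h_0)$, of the ratio between the area elements of $g$ and $h_0$.

\begin{thm}\label{codim.thm}
If $1\leq k\leq n-2$, the infimum of ${\rm Area}^k_{\rm Id}(g/h_0)$ over the metrics on $N$ with $R(g)\geq-n(n-1)$ is zero.
\end{thm}

In particular, the conjecture for $2$-planes in \cite{jiang} is false for every $n\geq4$. Theorem \ref{codim.thm} is an application of the drawstrings of Kazaras and Xu \cite{KX}.

\subsection{Sketch of proofs}
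Suppose for the moment that each $y\in\D$ determines a minimal hypersurface $\Sigma_y\subset\widehat M$ which depends smoothly on $y$. The space $\D$ is de Sitter space, and moving $y$ in a timelike direction pushes $\Sigma_y$ to one side. The derivative in $y$ is thus a Jacobi field with values in the timelike cone of $T_y\D$. Write it as $\phi P$, with $\phi>0$ and $P:\Sigma_y\to\H^{n-1}$. The Jacobi and Gauss equations give
\begin{equation}\label{idea}
R(\Sigma_y)-2\frac{\Delta\phi}\phi-2|dP|^2=R(g)+|A|^2\geq-n(n-1).
\end{equation}
The term $|dP|^2$ is absent from the usual stability argument. With it, \eqref{idea} is an equality for a hyperplane in $\H^n$ with $\phi$ constant.

The main step is Theorem \ref{volume.thm}, which turns an inequality like \eqref{idea} into a sharp bound for the volume. We attach to a metric and a map a weighted volume, and we choose a pair that nearly minimizes it. Two deformations show that, outside a small set, the map almost does not increase volume and the weighted volume almost dominates the Riemannian one. The first deformation stretches the metric along the map while smoothing the map. Its effect is governed by the Bochner formula of Eells and Sampson \cite{ES}, and this is where the sharp constant comes from. A slicing argument then shows that the degree cannot be carried by the small set. To avoid singularities of $\Sigma_y$, we replace $\Sigma_y\times\R$ by a steep graph over $\widehat M$.

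Several of the tools come from earlier work. The weighted volume is a form of the expander entropy of \cite{FIN} (see also \cite{perelman}), coupled to a map as in \cite{muller}. The preprint \cite{openai}, which bounds simplicial volume with a non-sharp constant, is the closest to ours in method. It works with measured families, deforms the metric by one graph for each coordinate of a map, and estimates degrees by ordered $\mu$-bubbles, moving the map away near their singular sets. Lemma \ref{formulas}(a), Lemma \ref{graph.lemm}, and Proposition \ref{degree.prop} are versions of these devices, and we prove them in the form we need. The treatment of singular sets also follows \cite{BHHSZ,BW,BZ}. The new ingredients are \eqref{idea} and the sharp estimate in Proposition \ref{stretch.prop}.

\section{Preliminaries}\label{prelim}

Set $m=n-1$. We may assume that $d>0$. The subgroup $T_*\pi_1(M)$ has finite index, and lifting $T$ to the corresponding cover of $N$ divides $d$, ${\rm Area}_T$, and $A_T$ by that index. Hence we may also assume that $\widehat M$ is connected.

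We use the hyperboloid model $\H^n\subset\R^{n,1}$, in which
$$\D=\{y:\la y,y\ra=1\},\qquad D_y=\H^n\cap y^\perp,\qquad\sinh r=\la T,y\ra.$$
For fixed $x$, the image of $dy$ under $r$ is $\cosh^m(r)\,dr$. Let $P_0(x,y)$ be the point of $D_y$ nearest to $T(x)$. For $v\in T_y\D=y^\perp$ we have
\begin{equation}\label{dr}
\partial_vr=\la P_0,v\ra.
\end{equation}
The sum of the singular values of a linear map is denoted by $|\cdot|_1$.

Given a metric $\gamma$ and a measure $\mu=e^{-f}dV_\gamma$, let $\dv_\mu$ and $\Delta_\mu$ be the weighted divergence and Laplacian, and set
$$Ric_\mu=Ric+\nabla^2f,\qquad R(\gamma,\mu)=R(\gamma)+2\Delta f-|\nabla f|^2=\tr Ric_\mu+\Delta_\mu f.$$
For a positive function $\phi$,
\begin{equation}\label{weight}
R(\gamma,\phi\mu)=R(\gamma,\mu)-2\frac{\Delta_\mu\phi}{\phi}+|\nabla\log\phi|^2.
\end{equation}
Let $\Sigma$ be a hypersurface with unit normal $\mathbf n$, second fundamental form $A$, and weighted mean curvature $h=\tr A-\partial_{\mathbf n}f$. Write $\Delta_f$ for the Laplacian of $(\Sigma,e^{-f}dV_\Sigma)$. The Gauss equation gives
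\begin{equation}\label{gauss}
R(\Sigma,e^{-f}dV_\Sigma)=R(\gamma,\mu)-2Ric_\mu(\mathbf n,\mathbf n)+h^2-|A|^2.
\end{equation}
Under a normal variation with speed $\phi$, the derivative of $h$ is $-\Delta_f\phi-(|A|^2+Ric_\mu(\mathbf n,\mathbf n))\phi$.

\begin{lemm}\label{formulas}
Let $\gamma$ be a metric on an $n$-manifold and keep $\mu$ fixed.

{\rm(a)} Let $\gamma'=\gamma+du^2$, $W=\sqrt{1+|\nabla u|^2}$, $X=\nabla u/W$, $h=\dv_\mu X$, and $A=\nabla^2u/W$. Then
$$R(\gamma',\mu)=R(\gamma,\mu)+|A|_{\gamma'}^2+|d\log W|^2_{\gamma'}+h^2+2X(h).$$

{\rm(b)} Let $\gamma'^{-1}=\gamma^{-1}+\Pi$ with $|\Pi|\leq1/2$. Then, with a dimensional constant,
$$R(\gamma',\mu)=R(\gamma,\mu)+\la Ric_\mu,\Pi\ra-\dv_\mu\dv_\mu\Pi+O(|\nabla\Pi|^2).$$

{\rm(c)} Let $\gamma'=e^{2a}\gamma$ and $Z=2e^{-2a}\nabla a$. Then
$$R(\gamma',\mu)=e^{-2a}\big(R(\gamma,\mu)-2\la\nabla f,\nabla a\ra-(n+2)|\nabla a|^2\big)+\dv_\mu Z+|Z|_{\gamma'}^2.$$
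\end{lemm}

\begin{proof}
(a) The graph of $u$ has metric $\gamma'$, unit normal $(X,-1/W)$, and weighted mean curvature $h$. Vertical translation gives the Jacobi equation
\begin{equation}\label{vertical}
\Delta_f(W^{-1})=-\big(|A|^2+Ric_\mu(X,X)+X(h)\big)W^{-1}.
\end{equation}
Since $\mu=W^{-1}e^{-f}dV_{\gamma'}$, the identity follows from \eqref{weight} and \eqref{gauss}.

(b) Let $\Xi=\nabla'-\nabla$ and $\ell=\log(dV_{\gamma'}/dV_\gamma)$, so that $\Xi^l_{lj}=\partial_j\ell$. Then
$$(Ric_\mu')_{ij}=(Ric_\mu)_{ij}+(\nabla_l-\partial_lf)\Xi^l_{ij}-\Xi^l_{ip}\Xi^p_{lj}.$$
Contract with $\gamma'^{-1}$ and add $\dv_\mu(\gamma'^{-1}d(f+\ell))$. The result follows from $\gamma'^{ij}\Xi^l_{ij}+\gamma'^{lj}\partial_j\ell=-\nabla_j\Pi^{jl}$ and $\Xi=O(|\nabla\Pi|)$.

(c) This is the formula for a conformal change, with $f$ replaced by $f+na$.
\end{proof}

\section{States and weighted volume}

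\subsection{States}
A {\em field} is a family of smooth tensor fields on $\widehat M$, indexed by $y$ in an invariant conull subset of $\D$, which is Borel in $y$ and $\Gamma$-invariant. It is {\em bounded} if it and each of its $g$-covariant derivatives are uniformly bounded. A {\em weight} is a family of measures $e^{-f}dV_g$, where $f$ is a field and $df$ is bounded.

Integrals over $(\widehat M\times\D)/\Gamma$ can be computed by inserting a function in $C_c^\infty(\widehat M)$ whose translates sum to one. It follows that $\int\dv_\mu Z\,d\mu=0$ if $Z$ is bounded and $\mu$ is a weight of finite mass. We also use {\em unfolding}: a nonnegative invariant function of $y$ and two points can be integrated with either point restricted to a fundamental domain. On $\widehat M$ the maximum principle is always applied in the Omori--Yau form.

Fix $\alpha\in[1,4]$, $\eps\in(0,1)$, and $K\geq2n/\eps$. Set
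$$\kappa=n-2+\alpha,\qquad V(t)=\sqrt{1+\eps^2t^2},\qquad\chi=e^{-V},\qquad I=\int_\R\chi\,dt,$$
and $\V_0=d\vol(N)I$. Let $Y_y=D_y\times\R$ with the product metric.

A {\em state} is a pair $(\gamma,F)$. Here $\gamma$ is a bounded field of metrics with bounded inverse, and $F=(P,t):\widehat M\to Y_y$ is an equivariant Borel family of smooth maps. We require that $dP$ and $t-Kr$ be bounded, and that $\sup\dist(P,P_0)<\infty$. Each $F$ is proper and has degree $\pm d$, because it is at bounded distance from $(P_0,Kr)$. The energy density of a state is
$$E=\alpha|dP|_\gamma^2+\kappa|dt|_\gamma^2,\qquad\text{so that}\quad|dF|^2\leq E\leq\kappa|dF|^2.$$

\begin{thm}\label{volume.thm}
For every $\delta>0$ there is $\eps_0=\eps_0(N,\alpha,\delta)$ such that, if $\eps\leq\eps_0$, then every state and every weight $\mu$ satisfy
$$\int\exp\Big(-\frac{R(\gamma,\mu)-E+n\kappa}{2\kappa}\Big)\chi(t)\,dV_\gamma\geq(1-\delta)\V_0.$$
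\end{thm}

The exponent vanishes if $F$ is an isometry and $\mu=dV_\gamma$.

\subsection{Weighted volume}
Let $B$ be a large constant, depending only on $N$ and $\alpha$, to be fixed in Section \ref{partI}. Choose $L\geq400n\kappa$ larger than the energy density of the state in Theorem \ref{volume.thm}. Choose a smooth convex function $G$ with
$$G(z)=z\ \text{ for }z\leq L,\qquad zG''(z)\leq G'(z)/B,\qquad G'(z)=B\ \text{ for large }z.$$

Every state has a unique bounded field $q$ such that
\begin{equation}\label{nu}
\nu=e^{-q}\chi(t)\,dV_\gamma\quad\text{satisfies}\quad R(\gamma,\nu)-G(E)+n\kappa=2\kappa q.
\end{equation}
Indeed, the equation says that $2\Delta_{\chi dV_\gamma}q-|\nabla q|^2-2\kappa q$ equals a given bounded field. It is semilinear in $e^{-q/2}$ and has constant sub- and supersolutions, so it can be solved by exhaustion. The maximum principle gives uniqueness, and hence invariance. The {\em weighted volume} of the state is
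$$\V(\gamma,F)=\int d\nu.$$
It is finite because $\eps K\geq2n$.

\begin{lemm}\label{compare.lemm}
Let $(\gamma,F)$ be a state, $\mu=e^{-f}\chi(t)dV_\gamma$ a weight, $Z$ a bounded vector field, and $Q$ an invariant Borel function. If
$$R(\gamma,\mu)-G(E)+n\kappa-2\kappa f\geq2\kappa Q+\dv_\mu Z+|Z|^2,$$
then $\V(\gamma,F)\leq\int e^{-Q}d\mu$.
\end{lemm}

\begin{proof}
Write $\nu=e^{-p}\mu$, where $p=q-f$. By \eqref{weight} and \eqref{nu},
$$2\kappa(p-Q)\geq\dv_\nu(Z+2\nabla p)+|Z|^2+\la Z,\nabla p\ra+|\nabla p|^2.$$
Hence $\int(p-Q)\,d\nu\geq0$, and so $\int e^{-Q}d\mu=\int e^{p-Q}d\nu\geq\int d\nu$.
\end{proof}

Let $\V_*$ be the infimum of $\V$ over all states. Taking $Z=0$ in the lemma, we see that Theorem \ref{volume.thm} follows from
\begin{equation}\label{goal}
\V_*\geq(1-\delta)\V_0,
\end{equation}
provided that $\eps_0$ does not depend on $L$ or $G$.

The {\em gain} from a state $(\gamma,F)$, with measure $\nu$, to a state $(\gamma',F')$ is
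$$\G=R(\gamma',\nu)-R(\gamma,\nu)+G(E)-G(E')+2\kappa\big(V(t')-V(t)\big)-2\kappa\log\frac{dV_{\gamma'}}{dV_\gamma}.$$
Applying the lemma to $(\gamma',F')$ with $\mu=\nu$ gives
\begin{equation}\label{gain}
\G\geq2\kappa Q+\dv_\nu Z+|Z|^2_{\gamma'}\quad\Longrightarrow\quad\V(\gamma',F')\leq\int e^{-Q}d\nu.
\end{equation}

\section{Proof of Theorem \ref{volume.thm}: Part I}\label{partI}

In this section $c$ and $C$ are positive constants depending only on $N$ and $\alpha$. Constants in $O(\cdot)$ may also depend on $G$ and $\eps$, but never on the state or on $s$.

Fix a smooth nondecreasing function $\varphi_*:[0,\infty)\to[0,1]$ which vanishes exactly on $[0,n]$, equals $1$ on $[100n,\infty)$, and satisfies $z\varphi_*'(z)\leq1/2$. Set $\psi(z)=\varphi_*(z)(z-n)$.

\subsection{Stretching the metric}

\begin{prop}\label{stretch.prop}
If $B=B(N,\alpha)$ is large, there is $s_0=s_0(N,\alpha,G,\eps)>0$ with the following property. For every $s\leq s_0$ and every state with $s|dF|_\gamma^2\leq8n$, there is a state with $s|dF'|^2_{\gamma'}\leq4n$ and
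$$\V(\gamma',F')\leq(1+C\eps s)\V(\gamma,F)-cs\int\psi(|dF|_\gamma^2)\,d\nu.$$
\end{prop}

\begin{proof}
In the pointwise estimates below, $C$ does not depend on $B$. Set $\sigma=s/B$.

\smallskip
{\em Step 1: The construction.} The pairs $(y,p)$ with $p\in D_y$ form, modulo $\Gamma$, the unit tangent bundle of $N$. Each $D_y$ is isometrically immersed in this compact manifold with its Sasaki metric. By Nash's theorem there is an invariant family of isometric immersions $\iota:Y_y\to\R^k$, with last coordinate $t$, whose derivatives are uniformly bounded. Let $\II$ be their second fundamental form.

Choose $\delta_0>0$ so that the following holds whenever $p\in Y_y$ and all coordinates of $w\in\R^k$ are smaller than $2\delta_0$ in absolute value. The point $\iota(p)+w$ has a unique nearest point $\iota(p')$ with $p'$ near $p$, depending smoothly on the data, and $\dist(p,p')\leq2|w|$ and $|w|\sup|\II|\leq1/2$.

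Set $x=\iota\circ F$, $c_a=\alpha$ for $a<k$, $c_k=\kappa$, and $\beta(w)=\delta_0\tan(w/\delta_0)$. Starting from $\gamma_0=\gamma$, use Lemma \ref{graph.lemm} to solve, for $a=1,\dots,k$,
\begin{equation}\label{sweep}
\dv_\nu\frac{\nabla u^a}{W_a}=\tau^a:=\frac{c_a}\sigma\beta(u^a-x^a),\qquad\gamma_a=\gamma_{a-1}+s(du^a)^2,
\end{equation}
where $W_a=\sqrt{1+s|\nabla u^a|^2}$ and gradients refer to $\gamma_{a-1}$. Put $U=(u^a)$, $w=U-x$, and $\bar\gamma=\gamma_k$. Note that
\begin{equation}\label{wtau}
c_a|w^a|\leq\sigma|\tau^a|,\qquad0\leq\beta'(w^a)-1\leq C\sigma^2|\tau^a|^2.
\end{equation}
With $A_a$ the second fundamental form of the $a$-th graph, Lemma \ref{formulas}(a) gives
\begin{multline}\label{sweep.gain}
R(\bar\gamma,\nu)-R(\gamma,\nu)\\
\geq\sum_a\Big(|A_a|^2+s|\tau^a|^2+2Bc_a\beta'(w^a)\frac{\la du^a,dw^a\ra_{\gamma_{a-1}}}{W_a}\Big).
\end{multline}

From now on, unlabelled norms and derivatives refer to $\bar\gamma$. Define
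\begin{gather*}
e=|dU|^2,\qquad z=\sum_ac_a|du^a|^2,\qquad b=G'(z),\\
\varphi=\big(\eps+(1-\eps)\varphi_*(e)\big)b,\qquad\omega=1-\varphi/B.
\end{gather*}
Choose $e_*\geq100n$ with $G'(e_*)=B$. Then $b=\varphi=B$ and $\omega=0$ wherever $e\geq e_*$. The new metric undoes part of the stretching:
$$\gamma'^{-1}=\bar\gamma^{-1}+s\omega\sum_a\nabla u^a\otimes\nabla u^a.$$
The new map $F'$ is the nearest point projection of $U$. Thus $t'=u^k$ and $U=\iota(F')+w^\perp$, where $w^\perp$ is normal and $|w^\perp|\leq|w|$.

Let $dU^\top$ be the tangential part of $dU$ at $F'$. We have $dU^\top=(1-S)dF'$, where $\la S\cdot,\cdot\ra=\la\II,w^\perp\ra$. Hence $|dF'|\leq2|dU|$ in every metric, and
\begin{equation}\label{project}
E'\leq\sum_ac_a|du^a|^2_{\gamma'}+2\alpha\la\tr_{\gamma'}\II(dF',dF'),w^\perp\ra.
\end{equation}
The pair $(\gamma',F')$ is a state. Since $se\leq n$, and $e\leq e_*$ where $\omega\neq0$, we have $s|dF'|^2_{\gamma'}\leq4n$ for small $s$.

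We will find a bounded vector field $Z$, vanishing where $e\geq e_*+1$, with
\begin{equation}\label{pointwise}
\G\geq\dv_\nu Z+|Z|_{\gamma'}^2+\sigma\big(\tfrac12\psi(|dF|^2_\gamma)-C\eps\big).
\end{equation}
Because $s\psi(|dF|_\gamma^2)\leq8n$, the proposition then follows from \eqref{gain}.

\smallskip
{\em Step 2: Points where $e>e_*+1$.} Here $\gamma'=\bar\gamma$ and $G(E)-G(z)\geq B(E-z)$. Set $p_a=|du^a|^2_{\gamma_a}=|du^a|_{\gamma_{a-1}}^2/W_a^2$ and
$$D_a=|dx^a|_\gamma^2-|dx^a|^2_{\gamma_{a-1}}+|dx^a-du^a/W_a|^2_{\gamma_{a-1}}\geq0.$$
Then $\bar e:=\sum p_a\geq e$ and $|dx^a|_\gamma^2\leq2D_a+2p_a$. Completing the square,
$$|dx^a|^2_\gamma+2\frac{\la du^a,dw^a\ra_{\gamma_{a-1}}}{W_a}-|du^a|^2\geq D_a+2p_a(W_a-1).$$
We have $2(W_a-1)\geq sp_a$. Distinguishing $p_a\geq1$ from $p_a<1$, we also have $2\kappa\log W_a\leq Bp_a(W_a-1)+2\kappa s$ if $B\geq2\kappa$ and $s\leq1/2$.

Three losses remain. First, $\la du^a,dw^a\ra_{\gamma_{a-1}}/W_a\geq-\sqrt{8n}/s$ by the Lipschitz bound on $F$. By \eqref{wtau}, replacing $\beta'$ by $1$ in \eqref{sweep.gain} therefore costs at most $Cs|\tau|^2/B$. Second, \eqref{project} and \eqref{wtau} give $G(E')-G(z)\leq Cs|\tau|e$. Third, $2\kappa|V(t')-V(t)|\leq2s|\tau|$. For $B$ large, the three together are at most $s|\tau|^2+Cse^2$. Hence, for $B$ large,
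$$\G\geq\sum_aD_a+s\Big(\frac B{2k}-C\Big)\bar e^2\geq\sum_aD_a+s\bar e\geq\frac s2|dF|^2_\gamma,$$
which implies \eqref{pointwise}.

\smallskip
{\em Step 3: Expansion at points where $e\leq e_*+1$.} Set
\begin{gather*}
\mathsf B=\II(dU^\top,dU^\top),\qquad H=\tr\mathsf B,\qquad\mathcal Q=\sum_{a,j}c_a\la du^a,du^j\ra^2,\\
\E=1+|\nabla^2U|^2+|\tau|^2+s^{-1}|dw|^2,
\end{gather*}
and $\tau\cdot\nabla U=\sum_a\tau^a\nabla u^a$. We write $\succeq$ for an inequality that holds up to terms $O(s^{3/2}\E)$ and $\dv_\nu Z$, where $Z=O(s\E^{1/2})$ is bounded and vanishes for $e\geq e_*+1$. Note that $s|dw|=O(s^{3/2}\E)$ and $|dw|=O(s^{-1/2})$.

Each $\gamma_a$ differs from $\bar\gamma$ by $O(s)$, and its connection differs by $O(s|\nabla^2U|)$. The vector field in \eqref{sweep} equals $\nabla u^a+s\sum_j\zeta_{aj}\nabla u^j$, where the $\zeta_{aj}$ are smooth functions of $s$ and of the products $\la du^i,du^l\ra$. Therefore
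$$\Delta_\nu U=\tau+O(s\E^{1/2}),$$
with no dependence on the derivatives of the density of $\nu$. From \eqref{wtau} and \eqref{sweep.gain},
\begin{equation}\label{one}
R(\bar\gamma,\nu)-R(\gamma,\nu)\succeq s|\nabla^2U|^2+s|\tau|^2+2B\sum_ac_a\la du^a,dw^a\ra.
\end{equation}
Next apply Lemma \ref{formulas}(b) and the Bochner formula
$$Ric_\nu(\nabla u,\nabla u)=\dv_\nu\big(\tfrac12\nabla|\nabla u|^2-\Delta_\nu u\,\nabla u\big)+(\Delta_\nu u)^2-|\nabla^2u|^2.$$
Since $s\nabla\omega=-\sigma\nabla\varphi$, they give
\begin{equation}\label{two}
R(\gamma',\nu)-R(\bar\gamma,\nu)\succeq s\omega\big(|\tau|^2-|\nabla^2U|^2\big)+\sigma\la\nabla\varphi,\tfrac12\nabla e-\tau\cdot\nabla U\ra.
\end{equation}

We turn to the energy. From $\gamma^{-1}\geq\bar\gamma^{-1}+s\sum\nabla u^j\otimes\nabla u^j$ and $dx=dU-dw$,
$$E\geq z-2\sum_ac_a\la du^a,dw^a\ra+|dw|^2+s\mathcal Q-O(s|dw|).$$
The vector $H$ is normal and its last coordinate vanishes, so
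$$\alpha\la H,w^\perp\ra=\alpha\la H,w\ra+O(|w|^2)=\sigma\la H,\tau\ra+O(s^2\E).$$
Thus \eqref{project} gives $E'\leq z+s\omega\mathcal Q+2\sigma\la H,\tau\ra+O(s^2\E)$. The function $G$ is increasing and convex, $G''$ is bounded, and $s(1-\omega)=\sigma\varphi$. Hence
\begin{equation}\label{three}
G(E)-G(E')\succeq|dw|^2-2b\sum_ac_a\la du^a,dw^a\ra+\sigma b\varphi\mathcal Q-2\sigma b\la H,\tau\ra.
\end{equation}
Subtracting the divergence of $2(B-b)\sum c_aw^a\nabla u^a$ and using \eqref{wtau},
\begin{equation}\label{four}
2(B-b)\sum_ac_a\la du^a,dw^a\ra\succeq-2\sigma(B-b)|\tau|^2-2\sigma|\tau||\nabla b||dU|.
\end{equation}
Finally, $\log(dV_{\gamma'}/dV_\gamma)=\sigma\varphi e/2+O(s^2)$ and $\kappa|V(t')-V(t)|\leq\sigma\eps|\tau^k|$. Adding \eqref{one}--\eqref{four}, we obtain
\begin{multline}\label{sum}
\G\succeq|dw|^2+\sigma\Big(\varphi|\nabla^2U|^2+(2b-\varphi)|\tau|^2-2b\la H,\tau\ra\\
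+\varphi(b\mathcal Q-\kappa e)+\mathcal R-2\eps|\tau^k|\Big),
\end{multline}
where $\mathcal R=\la\nabla\varphi,\frac12\nabla e-\tau\cdot\nabla U\ra-2|\tau||\nabla b||dU|$.

\smallskip
{\em Step 4: Positivity.} Write $\nabla^2U=\mathsf B+\Theta$ and $\tau=H+\vartheta$. The first three terms in the parentheses of \eqref{sum} equal
$$\varphi(|\mathsf B|^2-|H|^2)+\varphi|\Theta|^2+(2b-\varphi)|\vartheta|^2+\mathcal C,$$
where $\mathcal C=2\varphi\la\mathsf B,\Theta\ra+2(b-\varphi)\la H,\vartheta\ra$. Let $\eta=dU-dU^\top$. Since $dx$ is tangent at $F$, we have $|\eta|=O(|dw|+|w|)=O((s\E)^{1/2})$.

We first dispose of $\mathcal C$. The normal part of $\nabla(dU^\top)$ is $\II(dF',dU^\top)=\mathsf B+O(|w|)$. So the normal parts of $\Theta$ and $\vartheta$ agree, up to $O(s\E^{1/2})$, with those of $\nabla\eta$ and $\dv_\nu\eta$. Let $\zeta=\zeta(e)$ be a cutoff equal to $1$ for $e\leq e_*$ and to $0$ for $e\geq e_*+1$. The tensor $\mathsf B$ is a combination of the $du^a\otimes du^j$ whose coefficients are smooth functions of $F'$. Hence $\dv_\nu(\zeta\varphi\mathsf B)$ and $\nabla(\zeta(b-\varphi)H)$ are $O(\E^{1/2})$. Moving the derivative off $\eta$, we get $\sigma\zeta\mathcal C\succeq0$. Where $\zeta\neq1$ we have $b=\varphi=B$. As $\mathcal Q\geq e^2/n$ and $|\mathsf B|\leq Ce$, for $B$ large we have there
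$$|\mathcal C|\leq\tfrac14\varphi|\Theta|^2+4\varphi|\mathsf B|^2\leq\tfrac14\varphi|\Theta|^2+\varphi(b-1)\mathcal Q.$$

Now we use the curvature of the target. Let $\pi$ be the pull-back of $h_0$ by the $D_y$-component of $dU^\top$; it has rank at most $m$. The Gauss equation of $\iota$ gives $|\mathsf B|^2-|H|^2=(\tr\pi)^2-|\pi|^2$. Since $\alpha\geq1$ and $\kappa=m-1+\alpha$, we have, up to $O(|\eta|)$,
\begin{align*}
|\mathsf B|^2-|H|^2+\mathcal Q&\geq(\tr\pi)^2+(\alpha-1)|\pi|^2+\kappa|du^k|^4\\
&\geq\kappa\Big(\frac{(\tr\pi)^2}m+|du^k|^4\Big)\geq\frac{\kappa e^2}n.
\end{align*}

It remains to bound $\mathcal R$. If $e\leq100n$, then $b\equiv1$ near the point, and $\tau\cdot dU=\vartheta\cdot dU+H\cdot\eta$. Completing the square and using $e\varphi_*'(e)\leq1/2$,
$$\mathcal R\geq-\tfrac14|\vartheta|^2-O(|\eta||\nabla^2U|).$$
If $e>100n$, then $\varphi=b$ and $|\nabla b||dU|\leq Cb|\nabla^2U|/B$. Hence, for $B$ large,
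$$\mathcal R\geq-\frac{Cb}B\big(|\Theta|^2+|\vartheta|^2+e^2\big)\geq-\frac\varphi4\big(|\Theta|^2+|\vartheta|^2\big)-\frac{\kappa\varphi}{2n}e(e-n).$$

We insert these estimates in \eqref{sum}. We use that $\tau^k=\vartheta^k$, that $\max\{\eps,\varphi_*(e)\}\leq\varphi\leq b$, and that $\varphi=\eps$ where $e\leq n$. The result is
$$\G\succeq|dw|^2+\sigma\Big(\frac\eps2|\Theta|^2+\frac12|\vartheta|^2+\frac12\psi(e)-C\eps\Big).$$
Since $\psi$ is Lipschitz, we may replace $\psi(e)$ by $\psi(|dF|^2_\gamma)$. Finally,
$$\E\leq O(1)+2|\Theta|^2+2|\vartheta|^2+s^{-1}|dw|^2,$$
so the right-hand side absorbs $O(s^{3/2}\E)$ and $|Z|^2_{\gamma'}$ when $s$ is small. This proves \eqref{pointwise}.
\end{proof}

\subsection{Shrinking the metric}
Fix a smooth function $\theta:\R\to[0,1]$ with $0\leq\theta'\leq1$ which vanishes exactly on $(-\infty,0]$. Set $\theta_1(q)=\theta(q)\min\{q,1\}$.

\begin{prop}\label{shrink.prop}
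After decreasing $s_0$, for every $s\leq s_0$ and every state with $s|dF|^2\leq8n$ there is a state $(\gamma',F)$ with
$$\V(\gamma',F)\leq(1+C\eps s)\V(\gamma,F)+Cs\int\psi(|dF|_\gamma^2)\,d\nu-cs\int\theta_1(q)\,d\nu.$$
\end{prop}

\begin{proof}
Let $\gamma'=e^{2a}\gamma$ with $a=-s\theta(q)$. By Lemma \ref{formulas}(c) and \eqref{nu}, $\G-\dv_\nu Z-|Z|^2_{\gamma'}$ is a sum of three terms. The first is
$$(e^{-2a}-1)(2\kappa q-n\kappa)-2n\kappa a\geq4\kappa s\theta_1(q)-Cs^2.$$
The second is
$$e^{-2a}\big(2s\theta'\la\nabla q,\nabla q+\nabla V(t)\ra-(n+2)s^2\theta'^2|\nabla q|^2\big)\geq-Cs\eps^2|dt|^2.$$
The third is $e^{-2a}G(E)-G(e^{-2a}E)$. It vanishes if $E\leq L/2$ and is at least $-CsE$ otherwise, so it is at least $-Cs\psi(|dF|^2)$.

Since $|dt|^2\leq C+2\psi(|dF|^2)$, we can apply \eqref{gain} with $Q=s(\theta_1(q)-C\psi(|dF|^2)-C\eps)$. The result follows because $s\psi(|dF|^2)\leq8n$.
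\end{proof}

\begin{cor}\label{good.state}
If $\V_*\leq\V_0$, there is a state with $\V(\gamma,F)\leq\V_*+C\eps\V_0$ and
$$\int\big(\psi(|dF|^2)+\theta_1(q)\big)\,d\nu\leq C\eps\V_0.$$
\end{cor}

\begin{proof}
Let $s=\min\{s_0,1\}$. Choose a state with $\V\leq\V_*+\eps s\V_0$, and then $j$ with $2^{-j}s|dF|^2\leq8n$. Apply Proposition \ref{stretch.prop} with the parameters $2^{-j}s,2^{1-j}s,\dots,s/2$ in turn. We arrive at a state with $s|dF|^2\leq8n$ and $\V\leq\V_*+C\eps s\V_0$. Apply each of the two propositions to this state with parameter $s$. The resulting states have weighted volume at least $\V_*$, and this gives the integral bound.
\end{proof}

\section{Proof of Theorem \ref{volume.thm}: Part II}

Corollary \ref{good.state} says nothing about a set of small $\nu$-measure, which could a priori carry the whole degree. The next proposition, proved in Appendix \ref{degree.app}, rules this out.

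\begin{prop}\label{degree.prop}
Let $k\geq1$, $\Lambda>0$, and $1/2<a<1$. Let $(\Sigma^k,\gamma)$ be an oriented Riemannian manifold without boundary, not necessarily complete or connected, with a smooth positive measure $\mu$. Let $x:\Sigma\to\R^k$ be a smooth proper map such that $|dx|=o(|x|^2)$ as $|x|\to\infty$, and let $\mathcal K\subset\R^k$ be compact and nonempty. If $\Phi$ is continuous and
$$2\Lambda|dx|_1-R(\gamma,\mu)-a\Lambda^2\dist(x,\mathcal K)^2\leq2\Lambda\Phi,$$
then
$$|\deg x|\vol(\mathcal K)\leq\int_\Sigma(\Phi_+/k)^k\,dV_\gamma.$$
\end{prop}

\begin{cor}\label{degree.cor}
For every $\delta>0$ there is a continuous function $\mathcal J\geq0$ on $[0,\infty)\times\R$, depending only on $n,\alpha,\delta$ and tending to zero at infinity, with the following properties.
\begin{itemize}
\item $\mathcal J(z,q)\leq(z/n)^n+\delta$ for $z\leq n$ and $q\leq0$.
\item Suppose that a state, a weight $\mu$, and an invariant Borel function $q$, continuous in $x$, satisfy $R(\gamma,\mu)\geq2\kappa q-n\kappa+|dF|^2$. Then
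$$\V_0\leq\int\mathcal J(|dF|_1,q)\,e^{-q}\chi(t)\,dV_\gamma.$$
\end{itemize}
\end{cor}

\begin{proof}
For $\rho,\Lambda>0$ put
$$\Phi_0(z,q)=z-\frac{z^2/n+2\kappa q-n\kappa}{2\Lambda},\qquad\rho'=\rho+2\sqrt{(\Phi_0)_+/\Lambda},$$
and
$$\mathcal J=e^{q+\rho'}\Big(\frac{(\Phi_0)_+}n\Big)^n\,\frac{\vol(B_{\rho'}\subset\H^m\times\R)}{\vol(B_\rho\subset\R^n)}.$$
This function tends to zero at infinity. The first property holds if $\rho$ is small and then $\Lambda$ is large.

For $p\in Y_y$, the map $\exp_p^{-1}$ is $1$-Lipschitz. So Proposition \ref{degree.prop} applies to $x=\exp_p^{-1}\circ F$, with $\mathcal K=\bar B_\rho$, $a=3/4$, and
$$\Phi=\Phi_0(|dF|_1,q)-\tfrac38\Lambda(|x|-\rho)_+^2.$$
The integrand vanishes unless $\dist(F,p)\leq\rho'$, and then $\chi(t(p))\leq e^{\rho'}\chi(t)$. Multiply the inequality by $\chi(t(p))$ and integrate over the pairs $(y,p)$ modulo $\Gamma$. The left-hand side becomes $\V_0\vol(B_\rho)$, and unfolding the right-hand side gives the second property.
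\end{proof}

\begin{proof}[Proof of Theorem \ref{volume.thm}]
We may assume that $\V_*\leq\V_0$. Take the state of Corollary \ref{good.state}. Since $G(E)\geq|dF|^2$, Corollary \ref{degree.cor} applies with $\mu=\nu$. There is $\delta'>0$ such that $\mathcal J\leq1+2\delta$ for $z\leq n+\delta'$ and $q\leq\delta'$. As $|dF|_1\leq\sqrt n|dF|$, the set where $|dF|_1>n+\delta'$ or $q>\delta'$ has $\nu$-measure at most $C(N,\alpha,\delta)\eps\V_0$. Therefore
$$\V_0\leq(1+2\delta)\V_*+C(N,\alpha,\delta)\eps\V_0.$$
After renaming $\delta$, this is \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{lar.thm}}

Assume that $R(g)\geq-n(n-1)$. Constants may now depend on $(M,g)$ and $T$. Fix $\lambda\in(0,1)$. By Lemma \ref{graph.lemm} there is a unique field $t$ such that $t-Kr$ is bounded and
\begin{equation}\label{capillary}
\dv_gX=h:=\lambda\Big(\frac tK-r\Big),\qquad X=\frac{\nabla t}W,\qquad W=\sqrt{1+|\nabla t|^2}.
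\end{equation}
Let $\tilde g=g+dt^2$ be the metric of the graph and $A$ its second fundamental form. Set
$$d\mathfrak a=I^{-1}\chi(t)\,dV_{\tilde g},\qquad\Psi(t)=I^{-1}\int_t^\infty\chi.$$
The function $\Psi(t)$ is admissible and $|D\Psi(t)|_g=|X|\,\mathfrak a$. We write $|\mathfrak a|$ for the total mass of $\mathfrak a$.

\begin{lemm}\label{area.lemm}
We have $|h|\leq C$ and $\int W^{-1}d\mathfrak a\leq C(\lambda)\eps$. For every admissible $u$,
\begin{multline*}
|\mathfrak a|+\lambda\int|r||\Psi(t)-u_0|\,dV_g\\
\leq\int|Du|_g+\lambda\int|r||u-u_0|\,dV_g+C(\lambda)\eps+\frac{C(\lambda,\eps)}K.
\end{multline*}
\end{lemm}

\begin{proof}
We compare with hemispheres, as in \cite{CF}. On a ball $B_\rho(x_0)$ of fixed small radius, the function $t+\sqrt{\rho^2-\dist(x_0,\cdot)^2}$ has an interior maximum $x_1$. There $h(x_1)\leq C$, and $t(x_0)\leq t(x_1)$. Hence $h(x_0)\leq C$, and the lower bound is similar.

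Thus $|t/K-r|\leq C/\lambda$. As $\eps K\geq2n$, it follows that $\int e^{-\eps|t|/2}dV_g\leq C(\lambda)$. Since $I$ is a constant multiple of $1/\eps$, this gives the second claim.

Integration by parts and $|X|\leq1$ give
$$\int|X|^2d\mathfrak a-\int|Du|_g\leq\int(\Psi(t)-u)h\,dV_g,$$
and $|X|^2=1-W^{-2}$. To finish, note that
$$(\Psi(t)-u)r=|r||\Psi(t)-u_0|-|r||u-u_0|,$$
while $(\Psi(t)-u)t\leq(\Psi(t)-1_{\{t<0\}})t\leq C(\eps)e^{-\eps|t|/2}$.
\end{proof}

\begin{lemm}\label{jacobi.lemm}
There are a positive field $\phi$ and an equivariant Borel family of smooth maps $P:\widehat M\to D_y$, with $d\log\phi$ and $dP$ bounded, such that in the metric $\tilde g$
\begin{equation}\label{jacobi}
\frac{\Delta\phi}\phi+|dP|^2+|A|^2+Ric_g(X,X)+\frac\lambda\phi\cosh\dist(P,P_0)=\lambda\Big(\frac1{KW}+X(r)\Big).
\end{equation}
\end{lemm}

\begin{proof}
The linearization of \eqref{capillary} is
$$\mathcal Lv=-\dv_g(W^{-1}\tilde g^{-1}dv)+\lambda v/K.$$
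We claim that for almost every $y$ the minimal positive Green's function of $\mathcal L$ can be applied to the $y^\perp$-valued function $\lambda P_0$.

Fix $o\in\H^n$. The curves $y(s)=\cosh(s)y_0-\sinh(s)o$, with $y_0\in\D\cap o^\perp$, foliate $\D$. The vector $y'(s)$ is timelike and past directed, so $r$ increases along these curves. By the maximum principle, $t$ is nondecreasing along them. Hence, at a fixed point of $\widehat M$, the difference quotients of $t$ in $s$ stay bounded for almost every $s$. They are nonnegative and solve linear elliptic equations with locally bounded right-hand sides. By the Harnack inequality and \eqref{dr}, they subconverge to a function $v\geq0$ with $\mathcal Lv=\lambda\la P_0,y'(s)\ra$. So the Green potential of $\la P_0,y'(s)\ra$ is finite. This positive function dominates every component of $P_0$ up to a constant, and the claim follows.

The potential $J$ of $\lambda P_0$ is Borel in $y$, equivariant, and future timelike, and $\mathcal LJ=\lambda P_0$. Write $J/W=\phi P$ with $\phi>0$ and $P\in D_y$. For null vectors $\xi\in y^\perp$, the derivatives of $\log|\la P_0,\xi\ra|$ are bounded uniformly in $\xi$ and $y$. By Lemma \ref{harnack.lemm}, the same holds for $\log|\la J,\xi\ra|$. Thus $d\log\phi$ and $dP$ are bounded.

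Combining $\mathcal LJ=\lambda P_0$ with \eqref{vertical} and $X(h)=\lambda\big((W-W^{-1})/K-X(r)\big)$, we find
\begin{equation}\label{vector.jacobi}
\Delta_{\tilde g}(\phi P)+\Big(|A|^2+Ric_g(X,X)-\frac\lambda{KW}-\lambda X(r)\Big)\phi P=-\lambda P_0.
\end{equation}
Pair this with $-P/\phi$, and use $\la P,P\ra=-1$ and $\la\Delta P,P\ra=-|dP|^2$.
\end{proof}

\subsection{Proof of inequality}
Let $\alpha\in[1,4]$, $\mu=\phi^{\alpha/2}dV_{\tilde g}$, and $F=(P,t)$. We have
$$R(\tilde g,\mu)=R(\tilde g)-\alpha\frac{\Delta\phi}\phi+\alpha\Big(1-\frac\alpha4\Big)|d\log\phi|^2.$$
Now use \eqref{gauss} and \eqref{jacobi}, together with $|dt|_{\tilde g}\leq1$ and $m\kappa=n(n-1)+(\alpha-2)m$. This gives
\begin{equation}\label{key}
R(\tilde g,\mu)-E+n\kappa\geq(\alpha-2)\big(Ric_g(X,X)+m\big)+\mathcal N_\alpha-C\lambda,
\end{equation}
where
$$\mathcal N_\alpha=(\alpha-1)|A|^2+\alpha\Big(1-\frac\alpha4\Big)|d\log\phi|^2+\frac{\alpha\lambda}\phi\cosh\dist(P,P_0)\geq0.$$

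The pair $(\tilde g,F)$ may fail to be a state, since $\dist(P,P_0)$ may be unbounded. Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $i\geq1$, let $P_i$ be the point which lies a fraction $\zeta(\dist(P,P_0)/i)$ of the way from $P_0$ to $P$. Then $(\tilde g,(P_i,t))$ is a state, $|dP_i|$ is bounded uniformly in $i$, and $P_i=P$ where $\dist(P,P_0)<i$. Theorem \ref{volume.thm} and dominated convergence give, for $\eps\leq\eps_0(N,\alpha,\delta)$,
\begin{equation}\label{main}
(1-\delta)\,d\vol(N)\leq e^{C\lambda}\int\exp\Big(-\frac{(\alpha-2)(Ric_g(X,X)+m)+\mathcal N_\alpha}{2\kappa}\Big)d\mathfrak a.
\end{equation}
For $\alpha=2$ the right-hand side is at most $e^{C\lambda}|\mathfrak a|$. Apply Lemma \ref{area.lemm} and let $K\to\infty$, then $\eps\to0$, and then $\lambda,\delta\to0$. We obtain $d\vol(N)\leq\int|Du|_g$ for every admissible $u$. Thus $A_T(g/h_0)\geq d$.

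\subsection{Proof of rigidity}\label{rigidity}
Suppose that $A_T(g/h_0)=d$. By Lemma \ref{area.lemm} and \eqref{main}, we can choose $\lambda_j\to0$, $\eps_j\to0$, and $K_j$ so that
\begin{equation}\label{sequence}
|\mathfrak a_j|\to d\vol(N),\qquad\int W^{-1}d\mathfrak a_j\to0.
\end{equation}
Convergence in measure will refer to $\mathfrak a_j$. By \eqref{main}, $\mathcal N_2\to0$ in measure. After passing to a subsequence, the images of $\mathfrak a_j$ under $X$ converge to a measure $\mathfrak a_\infty$ of mass $d\vol(N)$ on the unit tangent bundle of $M$.

\begin{lemm}
$Ric_g=-mg$.
\end{lemm}

\begin{proof}
Let $\mathsf E=Ric_g+mg$. By \eqref{main}, the function
$$\alpha\mapsto\int\exp\Big(-\frac{(\alpha-2)\mathsf E(v,v)}{2(n-2+\alpha)}\Big)d\mathfrak a_\infty(v)$$
has a minimum at $\alpha=2$. Hence $\int\mathsf E(v,v)\,d\mathfrak a_\infty=0$.

For a symmetric tensor $\mathsf k$ on $M$, set $\ell(\mathsf k)=\int(\tr\mathsf k-\mathsf k(v,v))\,d\mathfrak a_\infty$. Using the functions $\Psi(t_j)$ as competitors for the metric $g+s\mathsf k$, we find
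$$\vol(N)\,A_T((g+s\mathsf k)/h_0)\leq d\vol(N)+\tfrac s2\ell(\mathsf k)+O(s^2).$$
By the inequality already proved,
\begin{equation}\label{variation}
R(g+s\mathsf k)\geq-n(n-1)\ \text{ for small }s>0\quad\Longrightarrow\quad\ell(\mathsf k)\geq0.
\end{equation}
Recall that $DR(\mathsf k)=-\Delta\tr\mathsf k+\dv\dv\mathsf k-\la Ric,\mathsf k\ra$.

Suppose that $\{R(g)=-n(n-1)\}$ is not all of $M$. Choose a function without critical points on this set, and let $a$ be the exponential of a large multiple of it. Then $DR(-ag)=m(\Delta a-na)>0$ on the set, while $\ell(-ag)<0$. This contradicts \eqref{variation}. So $R(g)=-n(n-1)$, and $\mathsf E$ is trace free and divergence free.

If $\mathsf E\neq0$, solve $m(na-\Delta a)=|\mathsf E|^2-c$, with $c>0$ so small that $a>0$. Then $DR(-\mathsf E-ag)=c$ and $\ell(-\mathsf E-ag)<0$, again a contradiction.
\end{proof}

It remains to show that the Weyl tensor $\mathsf W$ vanishes. Let $\mathfrak b$ be the projection of $\mathfrak a_\infty$ to $M$.

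\begin{lemm}
$\mathsf W=0$ on the support of $\mathfrak b$.
\end{lemm}

\begin{proof}
The vertical extension of the unit normal of a graph has divergence $h$, and $|h|\leq C$. So the graphs bound sets in $\widehat M\times\R$ which are almost minimizers of perimeter, uniformly in $j$ and $y$. Their mean curvatures are restrictions of ambient functions with uniformly bounded derivatives. By compactness and De Giorgi's theorem \cite[Part III]{maggi}, every sequence of such boundaries subconverges locally, as measures and also smoothly away from a closed null set. Unfolding, we conclude that for each $\delta>0$ there is $\rho>0$ such that, outside a set of $\mathfrak a_j$-measure $\delta$, the graphs are uniformly smooth at scale $\rho$.

Near the remaining points, Lemma \ref{harnack.lemm} applied to \eqref{vector.jacobi} bounds all $\tilde g$-derivatives of $\log\phi$ and $P$, uniformly in $j$. By interpolation and unfolding, if a tensor with such bounds tends to zero in measure, then so do its derivatives. Since $\mathcal N_2\to0$, it follows that $A$, $\nabla A$, and $\Delta\phi/\phi$ tend to zero in measure. By \eqref{jacobi}, $|dP|^2\to m$ in measure, and hence $|dF|^2\to n$.

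By \eqref{key} with $\alpha=2$, Corollary \ref{degree.cor} applies to the truncated states $(\tilde g,F_i)$, where $F_i=(P_i,t)$, with
$$q=\min\Big\{-C\lambda_j,\ \frac{R(\tilde g,\mu)+n\kappa-|dF_i|^2}{2\kappa}\Big\},$$
and $q\to-C\lambda_j$ boundedly as $i\to\infty$. Let $i\to\infty$, then $j\to\infty$, and then $\delta\to0$. We get
$$d\vol(N)\leq\liminf_{j\to\infty}\int\min\{1,|dF|_1/n\}^n\,d\mathfrak a_j.$$
Therefore $|dF|_1\to n$ in measure, and all singular values of $dF$ tend to $1$.

Thus $F^*(h_0+dt^2)-\tilde g$ tends to zero in measure, together with its derivatives, and the curvature of $\tilde g$ approaches that of $\H^m\times\R$. Let $v$ be in the support of $\mathfrak a_\infty$. By the Gauss equation, all planes in $v^\perp$ have sectional curvature $-1$. By the Codazzi equation, $Rm_g(\cdot,\cdot,\cdot,v)$ vanishes on $v^\perp$. As $Ric_g=-mg$, the Weyl tensor vanishes at the base point of $v$.
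\end{proof}

If $\mathfrak b$ has full support we are done, so assume that it does not. Let $f=(n-\Delta)^{-1}\mathfrak b$, which is smooth and positive off the support. Given $\mathsf k$, solve $m(na-\Delta a)=DR(\mathsf k)$, so that $DR(\mathsf k-ag)=0$. Apply \eqref{variation} to $\pm(\mathsf k-ag)+cg$ and let $c\downarrow0$. This gives
$$\ell(\mathsf k)=\ell(ag)=\int_Mf\,DR(\mathsf k)\,dV_g.$$
Off the support we thus have $DR^*f=0$ and $\Delta f=nf$, that is, $\nabla^2f=fg$. This says that $(f,df)$ is parallel for a connection, which is analytic because $g$ is Einstein. So a germ of $f$ extends to a solution on the universal cover of $M$.

Commuting derivatives gives $\mathsf W(\cdot,\cdot,\cdot,\nabla f)=0$. The second Bianchi identity then gives $\nabla_{\nabla f}\mathsf W=-2f\mathsf W$. If $\mathsf W\neq0$, the function $f$ therefore vanishes at every maximum point of $|\mathsf W|$, and these points meet every ball of some fixed radius. On the other hand, $f''=f$ along unit speed geodesics and $|\nabla f|^2-f^2$ is constant. So there are points where $f$ is arbitrarily large and $|\nabla f|/f$ is arbitrarily close to $1$, and $f$ is positive on arbitrarily large balls around them. This contradiction shows that $\mathsf W=0$, and so $g$ is hyperbolic. \qed

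\section{Proofs of Theorem \ref{aar.thm} and Corollary \ref{closed.cor}}

\begin{proof}[Proof of Theorem \ref{aar.thm}]
The inequality follows from \eqref{relax} and Theorem \ref{lar.thm}, and Riemannian coverings give equality. Suppose that equality holds. Then $g$ is hyperbolic and $u_0$ realizes $A_T(g/h_0)$.

We claim that $T^{-1}(D_y)$ is totally geodesic for almost every $y$. Apply Lemma \ref{area.lemm} with $u=u_0$, and note that $|\mathfrak a|\geq\int|D\Psi(t)|\geq\int|Du_0|$. Choosing $\eps_j$ small and $K_j$ large in terms of $\lambda_j$, we obtain \eqref{sequence} together with
$$\int|r||\Psi(t_j)-u_0|\,dV_g\to0.$$
As in Section \ref{rigidity}, $A\to0$ in measure. We have
$$|\Psi(t)-u_0|=I^{-1}\int_\R\chi(c)\,|1_{\{t<c\}}-u_0|\,dc.$$
By Fubini's theorem, for almost every $y$ and every ball $U\subset\widehat M$ there are a subsequence and heights $c_j$ with two properties. The regions above the graphs of $t_j-c_j$ converge in $L^1(U\times(-1,1))$ to $\{r<0\}\times(-1,1)$. Also, $A\to0$ in measure on these pieces of the graphs. By Sard's theorem the limit has smooth boundary for almost every $y$, and then the convergence is smooth by De Giorgi's theorem. The claim follows.

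Lift $T$ to a map $\H^n\to\H^n$ between the universal covers. The preimage of almost every hyperplane is a union of complete hyperplanes. Let $U$ be a small ball on which $T$ is a diffeomorphism. By continuity, every hyperplane that meets $U$ is mapped into a hyperplane. By the local form of the fundamental theorem of projective geometry, in the Klein model $T$ agrees on $U$ with a projective transformation $\Upsilon$. Every point of $\H^n$ is the intersection of the hyperplanes through it that meet $U$, so $T=\Upsilon$ everywhere. Hence $T:M\to N$ is a covering, and $\Upsilon$ maps the ball onto itself. Thus $\Upsilon$ is an isometry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed.cor}]
By Theorem \ref{lar.thm} and Mostow rigidity, $A_{\rm Id}(g/h_0)>1$. So it suffices to show that every sequence of distinct $S_i=D_{y_i}/\Gamma_i$ satisfies
\begin{equation}\label{liminf}
\liminf_{i\to\infty}\frac{\area_g([S_i])}{\area_{h_0}(S_i)}\geq A_{\rm Id}(g/h_0).
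\end{equation}

A hypersurface homotopic to $S_i$ lifts to $\H^n/\Gamma_i$ and separates its two ends. Let $\Omega_i\subset\H^n/\Gamma_i$ minimize the $g$-perimeter among sets lying between $\{r<-L_i\}$ and $\{r<L_i\}$. For $L_i$ large, this perimeter is at most $\area_g([S_i])+\area_{h_0}(S_i)/i$.

Let $v(c)=\vol_{h_0}(\Omega_i\cap\{r>c\})$. We have $\Delta_{h_0}r=m\tanh r$. For almost every $c\geq1$, the divergence theorem and comparison with $\Omega_i\cap\{r<c\}$ give
$$v(c)\leq C\area_g(\partial\Omega_i\cap\{r>c\})\leq-Cv'(c).$$
So $v(c)\leq Ce^{-c/C}\area_{h_0}(S_i)$, and the same holds on the other side. Therefore the integral of $|r|\,|1_{\Omega_i}-u_0|$ over $\H^n/\Gamma_i$ is at most $C\area_{h_0}(S_i)$.

By the theorem of Mozes and Shah \cite{MS}, distinct closed totally geodesic hypersurfaces equidistribute. This means that
$$\mathfrak m_i=\frac{\vol(N)}{\area_{h_0}(S_i)}\sum_{y\in\Gamma y_i}\delta_y\longrightarrow dy$$
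weakly on $\D$. The lifts of $\Omega_i$ define an invariant function $u_i$ on $\H^n\times\Gamma y_i$. The measures $u_i\,dV_g\,d\mathfrak m_i$ subconverge to $u\,dV_g\,dy$, with $u$ invariant and $0\leq u\leq1$. The bound above makes $u$ admissible, and \eqref{liminf} follows from lower semicontinuity of the total variation.
\end{proof}

\section{Proof of Theorem \ref{codim.thm}}

We use the following result of Kazaras and Xu \cite[Theorem 1.1 and Section 2]{KX}. Let $\Sigma^{n-2}\subset N$ be closed, embedded, and oriented, and let $v_0<0$. For every $\eps>0$ there is a metric $g$ with $R(g)\geq-n(n-1)-\eps$, which equals $h_0$ outside the $\eps$-neighborhood of $\Sigma$, induces $e^{2v_0}h_0$ on $\Sigma$, and satisfies $g\leq e^{2(n-2)|v_0|}h_0$.

Fix $\delta>0$, and choose finitely many disjoint embedded cubes $[0,1]^n$ which cover all but a fraction $\delta$ of the volume of $N$. Constants may depend on these cubes. Divide each one by a grid of mesh $1/l$. Call $[1/l,1-1/l]^n$ the inner cube and its complement the shell.

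Consider the $k$-faces of the inner cube that do not lie in its boundary. In the interior of each, choose a compact convex disc containing all but a fraction $1/l$ of its area. Since $k\leq n-2$, these discs lie in disjoint embedded $(n-2)$-spheres in the open inner cube. Apply the result above to the spheres, with $e^{v_0}=1/l$ and $\eps$ small. We obtain a metric $g$, equal to $h_0$ outside the inner cubes, for which the $k$-skeleton of each inner cube has area at most $Cl^{n-k-1}$.

Let $\varphi$ be a diffeomorphism of $[0,1]$ which fixes the grid points and is the identity on the first and last grid intervals. Let $\zeta:[0,1]\to[0,1]$ vanish near $0$ and $1$, equal $1$ on $[1/l,1-1/l]$, and satisfy $|\zeta'|\leq Cl$. On each cube define
$$\Upsilon(x)_i=x_i+\Big(\prod_j\zeta(x_j)\Big)\big(\varphi(x_i)-x_i\big).$$
Coordinates in the two end intervals do not move, and the product depends only on them. So $\Upsilon$ extends by the identity to a diffeomorphism of $N$. It preserves the shells, and $|\partial_i\Upsilon|\leq C(1+\varphi'(x_i))$. Hence the shells contribute at most $C/l$ to ${\rm Area}^k_{\rm Id}(\Upsilon^*g/h_0)$. An inner cube contributes at most
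$$C\sum_{i_1<\dots<i_k}\int\varphi'(x_{i_1})\cdots\varphi'(x_{i_k})\,|\partial_{i_1}\wedge\dots\wedge\partial_{i_k}|_g(\Upsilon(x))\,dx.$$
Let $\varphi$ converge almost everywhere on $[1/l,1-1/l]$ to the map that rounds to the nearest grid point. After changing variables in $x_{i_1},\dots,x_{i_k}$, we see that the limit is at most $Cl^{k-n}$ times the $g$-area of the $k$-skeleton. Thus ${\rm Area}^k_{\rm Id}(\Upsilon^*g/h_0)\leq\delta+C/l$ for a suitable $\varphi$. The metric $2\Upsilon^*g$ has scalar curvature at least $-n(n-1)$, and the theorem follows. \qed

\appendix

\section{Auxiliary Results}

\subsection{Two elliptic lemmas}

\begin{lemm}\label{graph.lemm}
Let $\gamma$ be a bounded field of metrics with bounded inverse, $\mu$ a weight, and $x$ a scalar field with $dx$ bounded. Let $\beta(w)=c_1w$ or $\beta(w)=c_1\tan(c_2w)$, with $c_1,c_2>0$. There is a unique field $u$ with
$$\dv_\mu\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=\beta(u-x)$$
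such that $u-x$ is bounded and, in the second case, $\sup c_2|u-x|<\pi/2$.
\end{lemm}

\begin{proof}
Fix $y$, and let $h_x$ be the left-hand side evaluated at $u=x$. We use the continuity method for $u-x$ in the space of functions with uniform $C^{2,1/2}$ bounds, with right-hand side $h=\beta(u-x)+(1-s)h_x$ for $0\leq s\leq1$. At $s=0$ the solution is $u=x$. The linearization is invertible because $\beta'\geq c>0$.

The maximum principle gives $|\beta(u-x)|\leq\sup|h_x|$. Hence $X(h)\geq cW-C$, and \eqref{vertical} gives $\Delta_f(W^{-1})\leq CW^{-1}-c$. By the maximum principle, $W\leq C/c$. The De Giorgi--Nash and Schauder estimates bound all higher derivatives, uniformly in $s$ and $y$. Uniqueness follows from the maximum principle. It implies invariance, and also continuous dependence on the data in $C^\infty_{\rm loc}$, so $u$ is Borel in $y$.
\end{proof}

\begin{lemm}\label{harnack.lemm}
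Let $\mathcal L=-a^{ij}\partial_i\partial_j+b^i\partial_i+c$ be uniformly elliptic on a ball, with coefficients bounded in every $C^l$. Suppose that $v>0$, that $\mathcal Lv=f>0$, and that all derivatives of $\log f$ are bounded. Then all derivatives of $\log v$ at the center are bounded in terms of these data.
\end{lemm}

\begin{proof}
Shrink the ball so that the maximum principle holds. Write $v=v_1+v_2$, where $\mathcal Lv_1=f$ with zero boundary values, so that $v_2\geq0$ and $\mathcal Lv_2=0$. At the center, $v_1\geq f/C$ and $|\nabla^lv_1|\leq C_lf$. The Harnack and Schauder estimates give $|\nabla^lv_2|\leq C_lv_2$ there.
\end{proof}

\subsection{Proof of Proposition \ref{degree.prop}}\label{degree.app}
We use the following regularity theorem. In a $k$-manifold, let $\Omega$ minimize a smoothly weighted perimeter plus the integral of a smooth function. Then $\partial\Omega$ is smooth outside a closed set, which is empty for $k\leq7$ and whose compact subsets have upper Minkowski dimension at most $k-8$. See \cite{CN,NV} and, for this setting, \cite[Theorem 3.34]{BW}.

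We argue by induction on $k$. Write $\mu=e^{-f}dV_\gamma$ and $x=(x_1,x')$, set $\mathcal K_c=\{z':(c,z')\in\mathcal K\}$, and fix $a'\in(a,1)$. The parameter $c$ ranges over a bounded interval containing the projection of $\mathcal K$.

\smallskip
{\em Step 1: Ordered slices.} Let $L$ be large and $\mathcal U=\{|x|<4L\}$. Let $\xi$ be an odd smooth function with $\xi(s)=s$ for $|s|\leq L/2$, and $1\leq\xi'\leq C(\xi/L)^2$ elsewhere. With $C$ an absolute constant, $\xi(L)$ can be made as large as we wish. Set $h_c=\Lambda(c-\xi(x_1))$, and let $\Omega_c\subset\mathcal U$ minimize
$$\int_{\mathcal U\cap\partial^*\Omega}e^{-f}-\int_\Omega h_c\,d\mu.$$
Since $h_c$ is strictly increasing in $c$, comparison with unions and intersections shows that the sets $\Omega_c$ increase with $c$.

A small geodesic ball carries a vector field of length at most one which equals the outer normal on the boundary. If $|h_c|$ exceeds its divergence throughout the ball, then the ball lies inside or outside $\Omega_c$, according to the sign of $h_c$. So, for $\xi(L)$ large, $\Omega_c$ contains a neighborhood of $\{x_1=-2L,\,|x'|\leq L\}$ and misses a neighborhood of $\{x_1=2L,\,|x'|\leq L\}$.

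Let $\Sigma_c$ be the regular part of $\partial\Omega_c\cap\{|x_1|<2L,\,|x'|<L\}$, and let $\mathcal S$ be the singular set of $\partial\Omega_c$ in $\{|x|\leq3L\}$. For almost every $z'$ with $|z'|<L$, the curve $\{x'=z'\}$ misses $\mathcal S$ and crosses $\Sigma_c$ transversally, with algebraic intersection number $\pm\deg x$.

\smallskip
{\em Step 2: The speed of the slices.} Fix a value of $c$ at which the monotone functions $\vol(\Omega_c)$ and $v(c)=\int_{\Omega_c}(\Phi_+/k)^kdV_\gamma$ are differentiable, and suppose $\mathcal K_c\neq\emptyset$. As $s\downarrow0$, the boundaries $\partial\Omega_{c+s}$ converge smoothly near compact subsets of $\Sigma_c$, as normal graphs of nonnegative functions. Divided by $s$, these functions are bounded in $L^1$, and they solve linear elliptic equations with bounded right-hand sides. They subconverge to $\phi\geq0$ with
$$-\Delta_f\phi-\big(|A|^2+Ric_\mu(\mathbf n,\mathbf n)+\partial_{\mathbf n}h_c\big)\phi=\Lambda,\qquad\int_{\Sigma_c}\phi\,(\Phi_+/k)^k\leq v'(c).$$
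The equation forces $\phi>0$. With $\mu_c=\phi e^{-f}dV_{\Sigma_c}$, \eqref{weight} and \eqref{gauss} give
\begin{equation}\label{slice}
R(\Sigma_c,\mu_c)-|\nabla\log\phi|^2\geq R(\gamma,\mu)+h_c^2+2\partial_{\mathbf n}h_c+2\Lambda/\phi.
\end{equation}

Let $\Upsilon$ be a radial diffeomorphism from the unit ball onto $\R^{k-1}$ with $\Upsilon(z)=z$ for $|z|\leq1/2$, $|\Upsilon(z)|\geq|z|$ everywhere, and $|\Upsilon(z)|=(1-|z|)^{-2}$ near the boundary. Put $\hat x=L\Upsilon(x'/L)$ and $\bar x=(\xi(x_1),\hat x)$. Where $|x|\leq L/2$ we have $\bar x=x$. Elsewhere $|\bar x|\geq|x|\geq L/2$ and
$$|d\bar x|\leq C(|\bar x|/L)^2\sup_{\mathcal U}|dx|=o(1)|\bar x|^2\quad\text{as }L\to\infty.$$
For large $L$, independently of $\xi(L)$, the hypothesis of the proposition therefore holds along $\Sigma_c$ with $(\bar x,a')$ in place of $(x,a)$. Moreover,
$$|d\bar x|_1\geq\partial_{\mathbf n}\xi(x_1)+|d\hat x|_1,\qquad\Lambda^2\dist(\bar x,\mathcal K)^2\leq h_c^2+\Lambda^2\dist(\hat x,\mathcal K_c)^2,$$
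where $d\hat x$ is restricted to $\Sigma_c$. With \eqref{slice}, we obtain
\begin{equation}\label{descend}
2\Lambda|d\hat x|_1-R(\Sigma_c,\mu_c)+|\nabla\log\phi|^2-a'\Lambda^2\dist(\hat x,\mathcal K_c)^2\leq2\Lambda(\Phi-1/\phi).
\end{equation}

If $k=1$, this says that $\phi\Phi\geq1$ at each point of $\Sigma_c$, and there are at least $|\deg x|$ such points. So $v'\geq|\deg x|$ almost everywhere on $\mathcal K$, which proves the proposition.

If $k\geq2$, we claim that
\begin{equation}\label{induct}
|\deg x|\vol(\mathcal K_c)\leq\int_{\Sigma_c}\Big(\frac{(\Phi-1/\phi)_+}{k-1}\Big)^{k-1}.
\end{equation}
By the inequality of arithmetic and geometric means, the integrand is at most $\phi(\Phi_+/k)^k$. So the claim gives $|\deg x|\vol(\mathcal K_c)\leq v'(c)$, and integration in $c$ finishes the proof.

If $\mathcal S=\emptyset$, then $\hat x$ is proper on $\Sigma_c$, has degree $\pm\deg x$, and satisfies $|d\hat x|\leq C(1+|\hat x|)^{3/2}$. In this case \eqref{induct} follows from \eqref{descend} and the induction hypothesis.

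\smallskip
{\em Step 3: The singular set.} Suppose that $\mathcal S\neq\emptyset$, so that $j=k-1\geq7$. Embed a neighborhood of $\bar{\mathcal U}$ isometrically in a Euclidean space, and let $\rho_p$ be the Euclidean distance to $p$. The mean curvature vector of $\Sigma_c$ and $\nabla f$ are bounded. With $l=j-5/2$, it follows that on $\Sigma_c$
$$\Delta_f\rho_p^{-l}\leq-\tfrac l2\rho_p^{-l-2}+C\rho_p^{-l-1}\leq-\rho_p^{-l-2}+C.$$
Let $\mathcal S_i$ be a maximal $2^{-i}$-separated subset of $\mathcal S$, and set
$$\varpi_0=\sum_{i\geq0}2^{-i(j-13/2)}\sum_{p\in\mathcal S_i}\rho_p^{-l}.$$
The sum of all the coefficients is finite, by the bound on the Minkowski dimension. Looking at the scale $2^{-i}\simeq\dist(\cdot,\mathcal S)$, we get $\varpi_0\geq\dist(\cdot,\mathcal S)^{-4}/C$, and hence $|\nabla\varpi_0|\leq C\varpi_0^{5/4}$. By Jensen's inequality, $\Delta_f\varpi_0\leq C-\varpi_0^{1+2/l}/C$.

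For $\delta>0$ put $\varpi=1+\delta\varpi_0$. Then $\Delta_f\varpi/\varpi\leq C\delta$, and $\Delta_f\varpi/\varpi\to-\infty$ at $\mathcal S$. By \eqref{weight} and the Cauchy--Schwarz inequality,
$$R(\Sigma_c,\varpi^{1/2}\mu_c)\geq R(\Sigma_c,\mu_c)-|\nabla\log\phi|^2-\frac{\Delta_f\varpi}\varpi+\frac12|\nabla\log\varpi|^2.$$

Translate $\hat x$ and $\mathcal K_c$ so that the origin is one of the generic values of Step 1. Then $|\hat x|$ is bounded away from zero near $\mathcal S$. For $\delta'>0$ set
$$\Xi=\delta'\varpi^{1/2},\qquad\tilde x=(1+\Xi)\hat x.$$
The map $\tilde x$ is proper on $\Sigma_c$. It has the same zeros as $\hat x$, with the same signs, so its degree is $\pm\deg x$. The gradient bound for $\varpi_0$ gives $|d\tilde x|=O((1+|\tilde x|)^{3/2})$. We also have
$$2\Lambda|d\tilde x|_1\leq2\Lambda(1+\Xi)|d\hat x|_1+\tfrac12|\nabla\log\varpi|^2+\tfrac12\Lambda^2\Xi^2|\hat x|^2.$$
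Since $\dist(\cdot,\mathcal K_c)^2-|\cdot|^2$ is Lipschitz,
$$\dist(\tilde x,\mathcal K_c)^2\geq\dist(\hat x,\mathcal K_c)^2+\Xi^2|\hat x|^2+\Xi\big(2|\hat x|^2-C|\hat x|\big).$$
Combining these inequalities with \eqref{descend} and $|d\hat x|\leq C(1+|\hat x|)^{3/2}$, we find
\begin{multline*}
2\Lambda|d\tilde x|_1-R(\Sigma_c,\varpi^{1/2}\mu_c)-a'\Lambda^2\dist(\tilde x,\mathcal K_c)^2\\
\leq2\Lambda(\Phi-1/\phi)+\frac{\Delta_f\varpi}\varpi+\Big[C\Xi-\big(a'-\tfrac12\big)\Lambda^2\Xi^2|\hat x|^2\Big].
\end{multline*}
Near $\mathcal S$ the bracket is bounded above independently of $\delta'$, so on a small neighborhood of $\mathcal S$ it is absorbed by $\Delta_f\varpi/\varpi$. Outside this neighborhood it is at most $\delta$ once $\delta'$ is small. The induction hypothesis thus applies to $\tilde x$ with the function $\Phi-1/\phi+C\delta$. Since $\Sigma_c$ has finite area and $\Phi$ is bounded on it, letting $\delta\to0$ gives \eqref{induct}. \qed

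\end{document}
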